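\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\Z{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\abs[1]{\lvert#1\rvert}

\title{The Rank Problem for Relatively Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper gives an algorithm that computes the minimal number of generators of any finitely generated torsion-free Kleinian group, cusps allowed, and of any limit group. It applies to all toral relatively hyperbolic groups whose finitely generated subgroups are relatively quasiconvex or contain virtual fibres. If a peripheral subgroup may be nilpotent of class two, the problem becomes unsolvable.
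\end{abstract}

\section{Introduction}

The \emph{rank} of a finitely generated group is the least size of a generating set. The \emph{rank problem} asks for an algorithm that computes it from a finite presentation. Unlike the word, conjugacy and isomorphism problems, it is unsolvable for torsion-free hyperbolic groups \cite{BMS}.

Kapovich and Weidmann \cite{KW04,KW05} solved it for torsion-free hyperbolic groups whose finitely generated subgroups are all quasiconvex, and for torsion-free Kleinian groups that are word-hyperbolic. This covers closed orientable hyperbolic $3$-manifolds. It does not cover manifolds with torus cusps, such as hyperbolic knot complements, or limit groups that contain $\Z^2$. To my knowledge the problem has remained open in both cases; see \cite{AFW} for a survey of decision problems for $3$-manifolds.

Cusps cause a real difficulty. The method of \cite{KW05} rests on the fact that there are only finitely many Nielsen classes of generating tuples of a given size. Already the figure-eight knot group has infinitely many Nielsen classes of generating pairs \cite{HW}.

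\smallskip
Two kinds of tools are available in the presence of cusps. First, relatively quasiconvex subgroups can be detected. After work of Kharlampovich, Miasnikov and Weil \cite{KMW} and of Kim \cite{Kim}, Carstensen \cite{Carstensen} gave a semi-algorithm that also returns the induced peripheral structure and the quasiconvexity constants. Second, Weidmann and Weller \cite{WW} developed foldings in relatively hyperbolic groups and deduced finiteness theorems for subgroups of Kleinian and of locally relatively quasiconvex groups. Together with \cite{KW05}, theirs is the closest earlier work. The remaining obstacle is that a detection algorithm handles one subgroup at a time, while generating tuples come in infinite families, parametrized by peripheral elements.

\smallskip
A group $G$ is \emph{toral relatively hyperbolic} if it is torsion-free and hyperbolic relative to finitely many finitely generated abelian subgroups. A \emph{virtual fibre} of $G$ will mean a finitely generated subgroup $N$ for which there is a finite index normal subgroup $G_0\trianglelefteq G$ with $N\trianglelefteq G_0$ and $G_0/N$ cyclic. Call $G$ \emph{tame} if every finitely generated subgroup is relatively quasiconvex or contains a virtual fibre. This does not depend on the choice of abelian peripheral structure, since for such structures a finitely generated subgroup is relatively quasiconvex exactly if it is undistorted \cite{Hruska}.

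\begin{theorem}\label{thm:main}
There is an algorithm whose input is a finite presentation of a tame toral relatively hyperbolic group $G$, finite generating sets of subgroups $H_1,\dots,H_s$, and an integer $r\geq0$, and which decides whether there are $g_1,\dots,g_s,t_1,\dots,t_r\in G$ with
\[
G=\langle g_1H_1g_1^{-1},\dots,g_sH_sg_s^{-1},t_1,\dots,t_r\rangle.
\]
In particular, taking $s=0$, the rank of $G$ is computable.
\end{theorem}

\begin{corollary}\label{cor:main}
The rank problem is solvable for finitely generated torsion-free Kleinian groups and for limit groups. The meridional rank of a hyperbolic link, i.e.\ the least number of meridians that generate its group, is computable.
\end{corollary}

One might expect the same to hold whenever subgroups can be detected and the peripheral groups are algorithmically well behaved. This is false.

\begin{theorem}\label{thm:nil}
There are a finitely generated torsion-free nilpotent group $P$ of class two, an element $a\in P$ and an integer $k$ with the following properties. For every non-trivial $z\in[P,P]$ the group
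\[
G_z=\langle P,t,u\mid u[z,t]u^{-1}=a\rangle
\]
is torsion-free and hyperbolic relative to $\{P\}$, and all its finitely generated subgroups are relatively quasiconvex. No algorithm decides, given $z$, whether $G_z$ has rank at most $k$.
\end{theorem}

The semi-algorithm of \cite{Carstensen} stops for every finitely generated subgroup of $G_z$, so detection alone cannot solve the rank problem.

\smallskip
The main idea is to compute with \emph{patterns}, which are finite descriptions of infinite families of subgroups. Their peripheral parameters are left undetermined for as long as possible. Members of a family with generic parameters are uniformly quasiconvex. For all other members one parameter can be replaced by a constant from a finite list.

Section~\ref{sec:prelim} collects the geometric and algorithmic tools. Section~\ref{sec:carriers} proves a Nielsen-type reduction for uniformly quasiconvex subgroups, and Section~\ref{sec:patterns} develops patterns. Section~\ref{sec:algorithm} contains the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}, and Section~\ref{sec:nil} that of Theorem~\ref{thm:nil}. Section~\ref{sec:discussion} discusses the hypotheses.

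\section{Preliminaries}\label{sec:prelim}

In Sections~\ref{sec:prelim}--\ref{sec:algorithm}, $G$ is a non-trivial toral relatively hyperbolic group, $\PP$ is a peripheral structure consisting of non-trivial free abelian groups, and $X$ is a finite symmetric generating set with $1\notin X$. The associated word metric is $d_X$, and $\abs{g}_X=d_X(1,g)$.

The \emph{coned-off graph} $\Gamma$ is obtained from the Cayley graph of $G$ by adding a \emph{cone vertex} for each coset $gP$ with $P\in\PP$, joined to every element of $gP$ by an edge of length $1/2$. This vertex is identified with the coset and is said to have \emph{type} $P$. The metric of $\Gamma$ is $d$, and $\abs g=d(1,g)$. On $G$ it is the word metric with respect to $X\cup\bigcup\PP$. The stabilizer of a vertex $\xi$ in a subgroup $H$ is $H_\xi$. Distinct cone vertices have trivially intersecting stabilizers in $G$. A subgroup $H$ is \emph{relatively quasiconvex} if for some $\nu$ every element of $G$ on a geodesic of $\Gamma$ between elements of $H$ has $d_X$-distance at most $\nu$ from $H$.

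\begin{theorem}[Dahmani \cite{Dahmani08}, Osin {\cite[Thm.~3.23]{Osin}}; cf.\ {\cite[Section~2]{Carstensen}}]\label{thm:bcp}
From a finite presentation of $G$ one can compute such a structure $\PP$, a finite relative presentation, solutions to the word problem and to the membership problem for each $P\in\PP$, and an integer $\delta\geq1$ such that geodesic triangles in $\Gamma$ are $\delta$-thin.

Moreover, for every $c\geq0$ one can compute an integer $\varepsilon(c)\geq1$ with the following properties. Let $q$ be a geodesic between elements of $G$, and let $p$ be an edge path with the same endpoints that is longer than $q$ by at most $c$.
\begin{enumerate}
\item[(i)] Every element of $G$ on $q$ has $d_X$-distance at most $\varepsilon(c)$ from an element of $G$ on $p$.
\item[(ii)] If $q$ passes through a cone vertex that $p$ avoids, then the two neighbours of this vertex on $q$ have $d_X$-distance at most $\varepsilon(c)$.
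\end{enumerate}
\end{theorem}

Statements (i) and (ii) are the bounded coset penetration property. It applies because, after cutting out loops, $p$ is a $(1,c)$-quasigeodesic without backtracking. Thinness is meant in the tripod sense. It implies $(x\cdot z)_w\geq\min\{(x\cdot y)_w,(y\cdot z)_w\}-\delta$ for Gromov products, and that each side of a geodesic quadrilateral lies within $2\delta$ of the other three.

The next three lemmas are standard; for the second see \cite{Dahmani06}. Proofs are included because the constants have to be computable.

\begin{lemma}\label{lem:chain}
Let $x_0,\dots,x_n\in\Gamma$, $n\geq1$, satisfy $(x_{j-1}\cdot x_{j+1})_{x_j}\leq C$ and $d(x_j,x_{j+1})\geq2C+2\delta+2$ for all $j$, where $C\geq 0$. Then $d(x_0,x_n)\geq2$.
\end{lemma}
\begin{proof}
If $(x_0\cdot x_j)_{x_{j-1}}\leq C+\delta$, then $(x_0\cdot x_{j-1})_{x_j}>C+\delta$, and hence $(x_0\cdot x_{j+1})_{x_j}\leq C+\delta$. By induction this holds for all $j$, and so $d(x_0,x_{j+1})\geq d(x_0,x_j)+2$.
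\end{proof}

\begin{lemma}\label{lem:corner}
Let $\kappa=\varepsilon(12\delta)$. Let $\xi$ be a cone vertex, let $x,y\neq\xi$ be vertices, and let $a,b$ be the second vertices of geodesics $[\xi,x]$ and $[\xi,y]$. If some geodesic $[x,y]$ avoids $\xi$, then $d_X(a,b)\leq\kappa$.

Consequently, a concatenation of non-trivial geodesics is geodesic if at each junction there is a cone vertex whose two neighbours on the path have $d_X$-distance greater than $\kappa$.
\end{lemma}
\begin{proof}
Let $x'\in[\xi,x]$ have distance $\min\{2\delta,d(\xi,x)\}$ from $\xi$, and define $y'$ likewise. The point $x'$ is joined to $[\xi,y]\cup[x,y]$ by a segment of length at most $\delta$ that avoids $\xi$, and symmetrically for $y'$. If one of the two segments does not end on $[x,y]$, it yields a path from $a$ to $b$ of length at most $6\delta$ avoiding $\xi$. Otherwise their ends are at most $6\delta$ apart on $[x,y]$, which yields such a path of length at most $12\delta$. Now apply Theorem~\ref{thm:bcp}(ii) to the geodesic $a,\xi,b$ if $a\neq b$. The last claim follows by induction on the number of pieces.
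\end{proof}

\begin{lemma}\label{lem:acyl}
For every integer $D\geq 0$ one can compute integers $R_D,N_D$ such that, for $x,y\in G$ with $d(x,y)\geq R_D$, at most $N_D$ elements of $G$ move both $x$ and $y$ by at most $D$.
\end{lemma}
\begin{proof}
Let $\varepsilon=\varepsilon(2D)$ and $R_D=2(D+\varepsilon+1)$. Let $q=[x,y]$ and let $z\in q$ have distance $R_D/2$ from $x$. If $g$ moves $x$ and $y$ by at most $D$, apply Theorem~\ref{thm:bcp}(i) to $[x,gx]\cup gq\cup[gy,y]$. As $z$ is more than $\varepsilon$ away from the two short sides, $d_X(z,gz')\leq\varepsilon$ for some $z'\in q\cap G$. Then $d(x,z')<R_D$. The pair $(z',gz')$ determines $g$, so $N_D=R_D(\abs X+1)^\varepsilon$ works.
\end{proof}

Finitely generated abelian groups satisfy the hypotheses of the main theorem of \cite{Carstensen}, namely that membership in finitely generated subgroups and their finiteness are decidable. In the present language that theorem reads as follows.

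\begin{theorem}[Carstensen \cite{Carstensen}]\label{thm:detect}
There is a semi-algorithm which, given a finite generating set $Y$ of $H\leq G$, stops exactly if $H$ is relatively quasiconvex. It then returns
\begin{itemize}
\item representatives $\xi_1,\dots,\xi_l$ of the $H$-orbits of cone vertices with non-trivial stabilizer in $H$, and generators of the groups $O_j=H_{\xi_j}$,
\item a linear function of $\abs h$ that bounds the length of $h\in H$ as a word in $Y\cup\bigcup O_j$, and
\item a constant $\nu$ as in the definition of relative quasiconvexity.
\end{itemize}
\end{theorem}

\begin{lemma}\label{lem:hull}
Let $H$ be relatively quasiconvex and given by generators, and let $S$ be a finite set of vertices of $\Gamma$.
\begin{enumerate}
\item[(a)] For vertices $v,v'$ one can decide whether $hv=v'$ for some $h\in H$, and find $h$. Thus one can decide membership in $H$ and compute generators of each $H_\xi$.
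\item[(b)] For a cone vertex $\xi\in S$ one can compute a finite subset $E$ of the coset $\xi$ such that every geodesic from $\xi$ to a vertex of $HS\setminus\{\xi\}$ has its second vertex in $H_\xi E$.
\item[(c)] One can compute $\nu'$ such that all geodesics between vertices of $HS$ lie within $d$-distance $\nu'$ of $H$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each of the finitely many vertices involved, fix an edge path from $1$ to it that contains no cone vertex except possibly its end.

(a) If $hv=v'$, then $\abs h\leq d(1,v)+d(1,v')$. Among all words in $Y\cup\bigcup O_j$ that represent such elements $h$, a shortest one therefore has computably bounded length. Say that a letter from $O_j$, preceded by the prefix $h_1$, \emph{sits} at $h_1\xi_j$. No letter sits at $v'$, since it could be deleted. No two letters sit at the same vertex, since the subword from the first to the second would lie in one $O_j$.

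Write $\xi_j=g_jP$. Represent each letter $g_jpg_j^{-1}\in O_j$ by a path that spells $g_j$ over $X$, crosses a cone vertex, and spells $g_j^{-1}$. Spell the letters from $Y$ over $X$. Continue from $h$ to $hv=v'$ and back to $1$ along translates of the fixed paths. This closed path has computably bounded length and visits each vertex at which a letter sits exactly once. By Theorem~\ref{thm:bcp}(ii), all $\abs p_X$ are computably bounded. So only a computable finite list of words has to be tested.

(b) Let $m$ bound the number of edges in any two of the fixed paths together. Let $\xi\neq x=hv$ with $h\in H$, $v\in S$. Join $x$ to $h$ by a translate of a fixed path, $h$ to $1$ by a geodesic, and $1$ to $\xi$ by a fixed path. Stop at the vertex $w$ just before the first visit of $\xi$. Then $w\in\xi$ and $d_X(w,H)\leq\nu+m$. The path from $x$ to $w$ avoids $\xi$ and consists of at most $m+1$ geodesics. By Lemma~\ref{lem:corner}, the second vertex of any geodesic $[\xi,x]$ has $d_X$-distance at most $(m+1)\kappa$ from $w$. So it lies in $Hb\cap\xi$ for some $b$ with $\abs b_X\leq\nu+m+(m+1)\kappa$. If $\xi$ has type $P$, then $Hb\cap\xi$ is non-empty exactly if $\xi$ lies in the $H$-orbit of the vertex $bP$, and in that case it is one $H_\xi$-orbit. A representative is found by (a).

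(c) By thinness of quadrilaterals, $\nu'=\nu+m+2\delta+1$ works.
\end{proof}

\section{Carriers}\label{sec:carriers}

Say that $(K_1,\dots,K_s;r)$ \emph{generates} $G$ if one conjugate of each subgroup $K_i$ and $r$ further elements generate $G$. Call $K\leq G$ \emph{$\nu$-convex} if all geodesics of $\Gamma$ between elements of $K$ lie within $d$-distance $\nu$ of $K$. Note that this refers to $d$ and not to $d_X$.

The following is a version of the reduction theorem of Kapovich and Weidmann \cite{KW04}. The proof uses carrier graphs of minimal length, an idea of White \cite{White} and Souto \cite{Souto}.

\begin{proposition}\label{prop:nielsen}
Given non-negative integers $\nu,r,s$ with $2r+s\geq2$, one can compute $R$ with the following property. If $K_1,\dots,K_s$ are $\nu$-convex and $(K_1,\dots,K_s;r)$ generates $G$, then there is $g\in G$ with $\abs g\leq R$ such that, after reordering the $K_i$, one of the following generates $G$:
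\begin{enumerate}
\item[(a)] $(\langle K_1,gK_2g^{-1}\rangle,K_3,\dots,K_s;r)$,
\item[(b)] $(\langle K_1,g\rangle,K_2,\dots,K_s;r-1)$,
\item[(c)] $(\langle g\rangle,K_1,\dots,K_s;r-1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider a finite connected graph $A$ with first Betti number $r$ and $s$ marked vertices. The marked vertices carry the groups $K_i$ and the others the trivial group; write $K_a$ for the group at $a$. Every oriented edge $e$ has a label $u_e\in G$, with $u_{\bar e}=u_e^{-1}$. A \emph{path} is a sequence $k_0,e_1,k_1,\dots,e_n,k_n$, where $e_1\cdots e_n$ is an edge path and the $k_j$ lie in the groups at its vertices. Its label is $k_0u_{e_1}k_1\cdots u_{e_n}k_n$. Call $A$ a \emph{carrier} if every element of $G$ labels a closed path at some, equivalently any, given vertex.

Choosing a maximal tree shows that carriers exist exactly if $(K_1,\dots,K_s;r)$ generates $G$. Since $2r+s\geq2$, each carrier has an edge. Let $\ell(A)$ be the sum of $\abs{u_e}$ over the unoriented edges, and let $\ell_0$ be its minimum over all carriers. Removing unmarked vertices of valence one or two does not increase $\ell$. So $\ell_0$ is attained by a carrier with at most $N=3r+2s$ edges.

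\medskip\noindent
\emph{Claim. For every integer $c\geq0$ one can compute $L(c)$ such that every carrier with $\ell(A)\leq\ell_0+c$ has an edge with $\abs{u_e}<L(c)$.}

\medskip
The claim implies the proposition. Start with a minimal carrier with at most $N$ edges and with $c=0$. If the short edge $e$ joins two marked vertices or is a loop, then $g=u_e$ satisfies (a), (b) or (c). Otherwise contract $e$, absorbing an unmarked endpoint and multiplying the labels at that endpoint by $u_e^{\pm1}$. This gives a carrier with fewer edges, to which the claim applies with $c+2NL(c)$ in place of $c$. After fewer than $N$ contractions the first case occurs.

To prove the claim, set
\[
C=c+3\delta,\quad T=2C+2\delta+2,\quad D=c+4\delta,\quad \tau=c+\nu+2\delta+1,
\]
\[
t=\max\{T+c,\ \tau+R_D+N_DT+2\delta+1\},\qquad L(c)=2t+T.
\]
Suppose $\abs{u_e}\geq L(c)$ for all $e$. Choose geodesics $\gamma_e$ from $1$ to $u_e$, parametrized by arc length, such that $u_e\gamma_{\bar e}$ is the reverse of $\gamma_e$. Let $z_e=\gamma_e(t)\in G$. If $e$ starts at $a$ and $k\in K_a$, then replacing $u_e$ by $ku_e$ gives a carrier. Hence $d(u_e,K_a)\geq\abs{u_e}-c$, and so
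\begin{equation}\label{eq:away}
j-c\leq d(\gamma_e(j),K_a)\leq j\qquad\text{for }0\leq j\leq\abs{u_e}.
\end{equation}

Let $e,e'$ be oriented edges starting at $a$, and let $k\in K_a$, with $e\neq e'$ or $k\neq1$. We show that
\begin{equation}\label{eq:turn}
d(z_e,kz_{e'})\geq T.
\end{equation}
Suppose first that $e\neq e'$. Subdivide to split off initial segments of $e$ and $e'$ labelled $z_e$ and $z_{e'}$. They do not overlap, even if $e'=\bar e$. Delete the initial segment of $e'$ and join the two new vertices by an edge labelled $z_e^{-1}kz_{e'}$. The result is a carrier of length $\ell(A)-t+d(z_e,kz_{e'})$. Thus $d(z_e,kz_{e'})\geq t-c\geq T$.

Now let $e=e'$ and assume $d(z_e,kz_e)<T$. Let $0\leq i\leq N_D$ and $j\in\{\tau,\tau+R_D\}$. Consider the quadrilateral with vertices $1,z_e,k^iz_e,k^i$, two of whose sides lie in $\gamma_e$ and $k^i\gamma_e$. The point $\gamma_e(j)$ is more than $2\delta$ away from $[1,k^i]$, by \eqref{eq:away} and $\nu$-convexity. It is more than $2\delta$ away from $[z_e,k^iz_e]$, which has length at most $N_DT$. So it is within $2\delta$ of some $k^i\gamma_e(j')$, and $\abs{j-j'}\leq c+2\delta$ by \eqref{eq:away}. Hence $k^i$ moves $\gamma_e(j)$ by at most $D$. As $G$ is torsion-free, these $N_D+1$ elements $k^i$ are distinct, contradicting Lemma~\ref{lem:acyl}. This proves \eqref{eq:turn}.

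Next let $y=\gamma_e(\abs{u_e}-t)$ and $\rho=(y\cdot kz_{e'})_{z_e}$. Since $t\geq\nu$, the geodesic $[z_e,kz_{e'}]$ lies within $t+2\delta$ of $K_a$. The point $\gamma_e(t+\rho)$ is within $\delta$ of this geodesic. So \eqref{eq:away} gives
\begin{equation}\label{eq:gromov}
(y\cdot kz_{e'})_{z_e}\leq C.
\end{equation}

Finally subdivide every edge at distance $t$ from both ends, and take one of the new vertices as base point. An element $x\in X$ labels a closed path there. Take one with the fewest edges. The new vertices cut it into pieces, which alternate between middle parts of edges and turns with labels $z_e^{-1}kz_{e'}$ as in \eqref{eq:turn}. By \eqref{eq:turn} and \eqref{eq:gromov}, the partial products of the labels of these pieces satisfy Lemma~\ref{lem:chain}. Thus $\abs x\geq2$, a contradiction.
\end{proof}

The elements with $\abs g\leq R$ form an infinite set, so the proposition does not yet give a finite search. The next section deals with all of them at once.

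\section{Patterns}\label{sec:patterns}

From now on $G$ is tame. Products within a peripheral subgroup are written additively.

\begin{definition}
A \emph{pattern} $\Pi$ consists of
\begin{itemize}
\item an integer $r\geq0$ and a finite graph with $s\geq0$ components, each with a base vertex,
\item a subgroup $H_a\leq G$ for each vertex $a$, given by finitely many generators, and
\item a cone vertex $\xi_e$ for each oriented edge $e$, such that $\xi_e$ and $\xi_{\bar e}$ have the same type.
\end{itemize}
A \emph{realization} is a choice of labels $u_e\in G$ with $u_{\bar e}=u_e^{-1}$ and $u_e\xi_{\bar e}=\xi_e$. Paths and their labels are defined as for carriers. The labels of the closed paths at the base vertices form subgroups $K_1,\dots,K_s$, the \emph{groups of the realization}. The pattern \emph{generates} if $(K_1,\dots,K_s;r)$ generates $G$ for some realization. Its \emph{complexity} is the pair consisting of $2r+s$ and the number of edges, ordered lexicographically.
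\end{definition}

If $\xi_e=gP$ and $\xi_{\bar e}=g'P$, the possible labels of $e$ are the elements $gpg'^{-1}$ with $p\in P$. So each edge carries one peripheral parameter. The groups of a realization matter only up to conjugacy.

An edge $e$ from $a$ to $b$ whose label $u\in G$ is prescribed can be \emph{absorbed}. If $a=b$, delete $e$ and replace $H_a$ by $\langle H_a,u\rangle$. Otherwise contract $e$, give the new vertex the group $\langle H_a,uH_bu^{-1}\rangle$, and replace $\xi_f$ by $u\xi_f$ for the other edges $f$ that started at $b$. The realizations of the new pattern have the same groups as the old realizations with $u_e=u$.

For an edge $e$ starting at $a$ with $\xi_e=gP$, let $C_e=g^{-1}H_ag\cap P$. As $P$ is abelian, this does not depend on $g$.

\begin{definition}
A pattern is \emph{saturated} if all $H_a$ are relatively quasiconvex and
\begin{enumerate}
\item[(S1)] $C_e=C_{\bar e}$ for all edges $e$, and
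\item[(S2)] if $e$ and $f$ start at $a$ and $\xi_f\in H_a\xi_e$, then $\xi_f=\xi_e$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:saturate}
Any pattern can be transformed algorithmically, without changing $r$, the graph or the groups of its realizations, into one that is saturated or in which an explicit virtual fibre lies in some $H_a$.
\end{lemma}
\begin{proof}
A virtual fibre in $H_a$ can be found by a search if there is one. Enumerate finite index normal subgroups $G_0$, elements $t\in G_0$, and subgroups $N\leq G_0$ generated by finitely many words in the generators of $H_a$. Look for words which show that $G_0=\langle N,t\rangle$ and $t^{\pm1}Nt^{\mp1}\leq N$. Run this search in parallel with Theorem~\ref{thm:detect}. By tameness one of the two stops. If a virtual fibre turns up at any time, we are done. Otherwise compute all $C_e$ by Lemma~\ref{lem:hull}(a).

Suppose $C_{\bar e}\not\leq C_e$, where $e$ runs from $a$ to $b$ and $\xi_e=gP$. In every realization $u_e(H_b)_{\xi_{\bar e}}u_e^{-1}=gC_{\bar e}g^{-1}$, because $P$ is abelian. So adding $gC_{\bar e}g^{-1}$ to $H_a$ does not change the groups of any realization. Do this and start again. Each round enlarges one of the finitely many groups $C_e$ and shrinks none. Ascending chains in finitely generated abelian groups stabilize, so (S1) is reached.

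To obtain (S2), choose orbit representatives among the cone vertices at each $a$, using Lemma~\ref{lem:hull}(a). Replacing $\xi_f=h\xi_e$ by $\xi_e$ corresponds to replacing $u_f$ by $h^{-1}u_f$. It changes neither the groups of the realizations nor $C_f$.
\end{proof}

Let $\Pi$ be saturated. A \emph{port} is a pair $\alpha=(a,\xi)$ such that $\xi=\xi_e$ for some edge $e$ starting at $a$. Every edge joins two ports. This makes the ports the vertices of a new graph, whose components are called \emph{clusters}. By (S1), all edges of a cluster have the same type $P$ and the same group $C=C_e\leq P$. For each port write its cone vertex as $\xi_\alpha=g_\alpha P$.

In a realization, an edge $e$ from $\alpha$ to $\beta$ has a label $g_\alpha p_eg_\beta^{-1}$ with $p_e\in P$. For ports $\alpha,\beta$ in one cluster put
\[
D_{\alpha\beta}=\{c+p_{e_1}+\dots+p_{e_n}\mid c\in C,\ e_1\cdots e_n\text{ a path from $\alpha$ to $\beta$ in the cluster}\}.
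\]
Then $O=D_{\alpha\alpha}$ is a subgroup of $P$ that depends only on the cluster, and each $D_{\alpha\beta}$ is a coset of $O$. The group of the realization at a base vertex $a_0$ consists of the products
\begin{equation}\label{eq:normal}
h_0w_1h_1\cdots w_nh_n,\qquad h_j\in H_{a_j},\quad w_j=g_{\alpha_j}d_jg_{\beta_j}^{-1},\quad d_j\in D_{\alpha_j\beta_j},
\end{equation}
where $\alpha_j$ is a port at $a_{j-1}$, $\beta_j$ is a port at $a_j$ in the same cluster, and $a_n=a_0$. In particular it is determined by the sets $D_{\alpha\beta}$.

Let $S_a$ consist of $1$ and the cone vertices of the ports at $a$. For each port $\alpha$ at $a$, Lemma~\ref{lem:hull}(b) provides a finite set $E_\alpha\subset P$ such that all geodesics from $\xi_\alpha$ to other vertices of $H_aS_a$ have their second vertex in $g_\alpha(C+E_\alpha)$. For each cluster define the computable finite set
\[
F=\{q+x-x'\mid q\in P,\ \abs q_X\leq\kappa,\ x,x'\in\textstyle\bigcup_\alpha E_\alpha\},
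\]
where $\alpha$ runs over its ports. It does not depend on the realization.

\begin{definition}
A realization is \emph{generic} if in every cluster $O\cap F\subseteq C$, and $D_{\alpha\beta}\cap F=\emptyset$ for $\alpha\neq\beta$.
\end{definition}

The next lemma is a combination theorem in the spirit of \cite{MP,WW}. What matters here is that its constant is computable and independent of the parameters.

\begin{lemma}\label{lem:generic}
For a saturated pattern one can compute $\nu$ such that all groups of all generic realizations are $\nu$-convex. If such a group equals $G$, then the group $H_{a_0}$ at its base vertex equals $G$.
\end{lemma}
\begin{proof}
Let $K$ be the group at $a_0$. Write $k\in K$ in the form \eqref{eq:normal} with $n$ minimal, and suppose $n\geq1$. Put $y_j=h_0w_1\cdots w_{j-1}h_{j-1}$ and
\[
\eta_0=1,\qquad \eta_j=y_j\xi_{\alpha_j}=y_jw_j\xi_{\beta_j}\quad(1\leq j\leq n),\qquad\eta_{n+1}=k.
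\]
Consecutive $\eta_j$ are distinct. Indeed, $\eta_j=\eta_{j+1}$ requires $0<j<n$ and $\xi_{\beta_j}=h_j\xi_{\alpha_{j+1}}$. By (S2) this gives $\beta_j=\alpha_{j+1}$ and $h_j\in g_{\beta_j}Cg_{\beta_j}^{-1}$. Then $w_jh_jw_{j+1}$ is a single factor of the form $w$, contradicting minimality.

Choose geodesics $[\eta_j,\eta_{j+1}]$. Fix $1\leq j\leq n$ and write $\alpha=\alpha_j$, $\beta=\beta_j$. We have $y_j^{-1}\eta_{j-1}\in H_{a_{j-1}}S_{a_{j-1}}$ and $(y_jw_j)^{-1}\eta_{j+1}\in H_{a_j}S_{a_j}$. So the two neighbours of $\eta_j$ on the concatenation lie in
\[
y_jg_\alpha(C+E_\alpha)\qquad\text{and}\qquad y_jw_jg_\beta(C+E_\beta)=y_jg_\alpha(d_j+C+E_\beta).
\]
If their $d_X$-distance were at most $\kappa$, then $d_j+C\subseteq D_{\alpha\beta}$ would meet $F$. Genericity would give $\alpha=\beta$ and $d_j\in C$. Then $w_j\in H_{a_j}$, again contradicting minimality. By Lemma~\ref{lem:corner} the concatenation is therefore a geodesic from $1$ to $k$.

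By Lemma~\ref{lem:hull}(c), each piece $[\eta_j,\eta_{j+1}]$ lies within a computable distance of the coset $h_0w_1\cdots h_{j-1}w_jH_{a_j}$, which is $H_{a_0}$ for $j=0$. Every element of this coset labels a path from $a_0$ to $a_j$. It can be completed to an element of $K$ by an embedded edge path from $a_j$ to $a_0$. The label of that path has computably bounded length in $\Gamma$, since $\abs{g_\alpha pg_\beta^{-1}}\leq\abs{g_\alpha}_X+1+\abs{g_\beta}_X$ for all $p\in P$. So the geodesic lies within a computable distance of $K$. For $n=0$ this follows directly from Lemma~\ref{lem:hull}(c). Any other geodesic from $1$ to $k$ is within $\delta$ of this one, which proves the first assertion.

Suppose $K=G$ and apply the above to $k\in X$. If $n\geq1$, the geodesic has length one and so has the vertices $1,\eta_1,k$. This gives $\abs k_X>\kappa\geq 1$, which is absurd. Hence $X\subseteq H_{a_0}$.
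\end{proof}

The infinitely many non-generic realizations fall into finitely many simpler patterns.

\begin{lemma}\label{lem:special}
For a saturated pattern $\Pi$ one can compute a finite list of patterns with the same $r$ and $s$ and with fewer edges, such that
\begin{enumerate}
\item each realization of a listed pattern has the same groups as some realization of $\Pi$, and
\item each non-generic realization of $\Pi$ has the same groups as some realization of a listed pattern.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a cluster with first Betti number $\rho$, and a spanning tree in it. In any realization, $O$ is generated by $C$ and the sums $p_1,\dots,p_\rho$ along the fundamental cycles. Each $D_{\alpha\beta}$ is the coset of $O$ that contains the sum along the tree path from $\alpha$ to $\beta$. The values on the tree edges and the sums $p_1,\dots,p_\rho$ can be prescribed independently and arbitrarily.

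It follows that the cluster can be \emph{rewired}: replace its edges by any tree on the same ports together with $\rho$ loops at one port. This changes neither the number of edges, nor $s$, nor the possible families $(D_{\alpha\beta})$. A given family is obtained by giving each tree edge from $\alpha$ to $\beta$ any value in $D_{\alpha\beta}$, and giving the loops any $\rho$ values that generate $O$ modulo $C$.

Each listed pattern will arise by rewiring one cluster, prescribing the label of one of its edges and absorbing that edge. So the first assertion holds. A realization can fail to be generic in two ways.

Suppose $f\in D_{\alpha\beta}\cap F$ with $\alpha\neq\beta$. Rewire so that the tree has an edge from $\alpha$ to $\beta$, and prescribe its label to be $g_\alpha fg_\beta^{-1}$. There are finitely many choices for $\alpha$, $\beta$ and $f$.

Suppose $f\in O\cap F$ and $f\notin C$. Then $f\equiv\sum n_ip_i$ modulo $C$, where not all $n_i$ vanish. Let $n\geq1$ be their greatest common divisor. After applying a matrix in $\mathrm{GL}_\rho(\Z)$ to $(p_1,\dots,p_\rho)$, we have $f\equiv np_1$ modulo $C$. Fix a decomposition of $P/C$ as the sum of $\Z^m$ and a finite group. The coordinates of $p_1$ in $\Z^m$ are bounded in absolute value by those of $f$. So after adding an element of $C$ to it, $p_1$ belongs to a computable finite set that depends only on $F$ and $C$. Rewire, and prescribe the label of one loop, at a port $\alpha$, to be $g_\alpha p_1g_\alpha^{-1}$.
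\end{proof}

\section{Algorithm}\label{sec:algorithm}

A pattern in which a virtual fibre has appeared can be settled directly. Virtual fibres are also the exceptional case in \cite{KW05}.

\begin{lemma}\label{lem:fibre}
Given a pattern and a virtual fibre $N\trianglelefteq G_0$ contained in one of its vertex groups, one can decide whether the pattern generates.
\end{lemma}
\begin{proof}
Let $M\leq G_0$ be the normal closure of $N$ in $G$. The group $Z=G_0/M$ is cyclic, and the map $G_0\to Z$ can be computed from the abelianization of $G_0$.

Let $K$ be a subgroup that contains a conjugate of $N$. If $KG_0=G$, then $K$ contains all conjugates of $N$, because $G_0$ normalizes each of them. So $M\leq K$ in this case. Thus $K=G$ exactly if $KG_0=G$ and $K\cap G_0$ maps onto $Z$.

The subgroups $K$ to be tested are generated by fixed words in constants and variables. The edge parameters range over peripheral groups, and the conjugators and the $r$ further elements range over $G$. Distinguish finitely many cases according to the images of the variables in $G/G_0$, and discard those in which $KG_0\neq G$. In each remaining case write each variable as a constant times an element $z$ of $G_0$, or of $G_0\cap P$ respectively. The image of $z$ in $Z$ ranges over a computable cyclic subgroup.

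Schreier's lemma gives generators of $K\cap G_0$ as words that are the same throughout the case. Since $G$ acts on $Z$ by automorphisms, their images in $Z$ are computable affine functions of integer variables. If $Z$ is finite, add its order as a further constant function. It remains to decide whether a given coset $b+\Lambda$ of a subgroup $\Lambda\leq\Z^q$ contains a vector whose entries have greatest common divisor $1$.

By the Smith normal form we may assume $b+\Lambda=\prod(b_i+d_i\Z)$ with $d_1\mid d_2\mid\cdots$. Discard the factors equal to $\{0\}$. If at most one factor remains, the question is trivial. Otherwise the answer is positive exactly if the $b_i$ and $d_i$ together have greatest common divisor $1$. This is clearly necessary. Conversely, choose entries $x_2,x_3,\dots$, not all zero, with greatest common divisor $g$. A prime dividing $b_1$, $d_1$ and $g$ would divide all $d_i$ and all $b_i$. So there is no such prime, and some $x_1\in b_1+d_1\Z$ is coprime to $g$.
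\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
One can decide whether $G$ is trivial, so assume it is not, and compute the data of Theorem~\ref{thm:bcp}. The question is whether the pattern with $s$ isolated vertices, groups $H_1,\dots,H_s$ and integer $r$ generates. The following recursive algorithm decides this for every pattern $\Pi$.

\begin{itemize}
\item Step 1: Apply Lemma~\ref{lem:saturate}. If a virtual fibre is found, return the answer given by Lemma~\ref{lem:fibre}. Otherwise $\Pi$ is now saturated.

\item Step 2: If $r=0$, $s=1$ and the group at the base vertex contains $X$, return ``yes''. This can be checked by Lemma~\ref{lem:hull}(a).

\item Step 3: Compute the list of Lemma~\ref{lem:special}.

\item Step 4: If $2r+s\geq2$, compute $\nu$ by Lemma~\ref{lem:generic} and then $R$ by Proposition~\ref{prop:nielsen}. Consider all paths with at most $R+1$ edges and trivial vertex groups in which each edge either has a prescribed label in $X\cup\{1\}$, or has $\xi_e=\xi_{\bar e}=P$ for some $P\in\PP$. Use each such path in all of the following ways, absorb the edges with prescribed labels, and add the resulting patterns to the list.
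\begin{enumerate}
\item[(a)] Join two distinct base vertices by the path, and keep the first as base vertex.
\item[(b)] If $r\geq1$, attach both its ends to one base vertex and lower $r$ by one.
\item[(c)] If $r\geq1$, close it up to form a new component and lower $r$ by one.
\end{enumerate}

\item Step 5: Run the algorithm on each listed pattern. Return ``yes'' if one of the answers is ``yes'', and ``no'' otherwise.
\end{itemize}

The list is finite and its members have smaller complexity than $\Pi$. The recursion tree is therefore finitely branching and has no infinite branch, so it is finite by K\"onig's lemma.

Suppose that a listed pattern generates. Then so does $\Pi$. For Step~3 this is Lemma~\ref{lem:special}(1). For Step~4, the label of the added path can serve as a conjugator in case (a). In cases (b) and (c) a conjugate of it can serve as one of the $r$ further elements.

Conversely, suppose that a realization of $\Pi$ shows that $\Pi$ generates. If it is not generic, then a pattern from Step~3 generates, by Lemma~\ref{lem:special}(2). So let it be generic. If $2r+s\leq1$, then $r=0$, $s=1$ and $K_1=G$. By Lemma~\ref{lem:generic}, Step~2 returns ``yes''. If $2r+s\geq2$, the groups $K_i$ are $\nu$-convex, and Proposition~\ref{prop:nielsen} provides an element $g$. It is a product of at most $R$ elements of $X\cup\bigcup\PP$, so it is a possible label of one of the paths in Step~4. The corresponding listed pattern generates.

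By induction over the recursion tree the answer is correct.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Limit groups are toral relatively hyperbolic, and all their finitely generated subgroups are relatively quasiconvex \cite{Dahmani03}. So they are tame.

A finitely generated torsion-free Kleinian group is isomorphic to a geometrically finite one, by the core theorem and Thurston's hyperbolization theorem \cite{Morgan}. Such a group is hyperbolic relative to its maximal parabolic subgroups, which are abelian, and its geometrically finite subgroups are relatively quasiconvex \cite{Hruska}. If the covolume is infinite, all finitely generated subgroups are geometrically finite \cite{Morgan}. If it is finite, the tameness theorem \cite{Agol,CG} and the covering theorem \cite{Canary} show that every other finitely generated subgroup contains the fibre group of a finite cover that fibres over the circle. Intersecting with the normal core of that cover gives a virtual fibre. So the group is tame.

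For the meridional rank, apply Theorem~\ref{thm:main} with $r=0$ and $s=1,2,\dots$ to all lists of $s$ cyclic groups generated by meridians, one fixed meridian being chosen for each component of the link.
\end{proof}

\section{Undecidability}\label{sec:nil}

This section proves Theorem~\ref{thm:nil}. Encoding Diophantine equations by commutators in nilpotent groups is a classical device; see \cite{Remeslennikov}. The point here is to force every small generating set of $G_z$ to contain a solution.

By Matiyasevich's theorem \cite{Mat} there are fixed integers $\alpha_{hi},\beta_{hi}$ such that no algorithm decides, given an integer vector $(\gamma_h)$, whether the finite system
\begin{equation}\label{eq:dioph}
\sum_{i=1}^m(\alpha_{hi}x_i+\beta_{hi}x_i^2)=\gamma_h\qquad\text{for all }h
\end{equation}
has an integer solution. Indeed, any polynomial equation can be put in this form using auxiliary variables and the identity $2xy=(x+y)^2-x^2-y^2$.

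Let $V$ be the free abelian group with basis $a,b_1,\dots,b_n$, where $n=3m$. Write elements of $\Lambda^2V$ as
\[
\omega=\sum_{j<l}\mu_{jl}\,b_j\wedge b_l+\sum_lw_l\,a\wedge b_l,
\]
and put $\mu_{lj}=-\mu_{jl}$ and $\mu_{jj}=0$. Divide the indices into consecutive triples $i',i'',i'''$ for $1\leq i\leq m$. Consider the linear equations
\[
\mu_{i'i''}=1,\qquad \mu_{i'i'''}-w_{i''}=0,\qquad\sum_i(\alpha_{hi}w_{i''}+\beta_{hi}w_{i'''})=\gamma_h,
\]
together with $\mu_{jl}=0$ for all other pairs $j<l$. They have the form $\theta(\omega)=z$, where $\theta\colon\Lambda^2V\to\Z^q$ is a fixed homomorphism and $z\neq0$ is computed from $(\gamma_h)$.

For $\mathbf n=(n_1,\dots,n_n)\in\Z^n$ let $W_{\mathbf n}\leq V$ be generated by the elements $b_j+n_ja$. Then $\Lambda^2W_{\mathbf n}$ consists of the $\omega$ with $w_l=\sum_jn_j\mu_{jl}$ for all $l$.

\begin{lemma}\label{lem:encode}
If \eqref{eq:dioph} is solvable, then $z\in\theta(\Lambda^2W_{\mathbf n})$ for some $\mathbf n$. If a non-zero multiple of $z$ lies in $\theta(\Lambda^2W_{\mathbf n})$ for some $\mathbf n$, then \eqref{eq:dioph} is solvable.
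\end{lemma}
\begin{proof}
Given a solution, take $n_{i'}=x_i$, $\mu_{i'i''}=1$ and $\mu_{i'i'''}=x_i$, and let the other $n_j$ and the other $\mu_{jl}$ with $j<l$ vanish. Then $w_{i''}=x_i$ and $w_{i'''}=x_i^2$.

Conversely, let $\omega\in\Lambda^2W_{\mathbf n}\otimes\mathbb Q$ satisfy $\theta(\omega)=z$. Then $w_{i''}=n_{i'}\mu_{i'i''}=n_{i'}$ and $w_{i'''}=n_{i'}\mu_{i'i'''}=n_{i'}^2$. So the integers $x_i=n_{i'}$ solve \eqref{eq:dioph}.
\end{proof}

The commutator subgroup of the free nilpotent group of class two on $a,b_1,\dots,b_n$ is $\Lambda^2V$. Let $P$ be the quotient of this group by $\ker\theta$. It is torsion-free, with $P/[P,P]=V$ and $[P,P]=\theta(\Lambda^2V)$. A subgroup with image $\bar A\leq V$ has commutator subgroup $\theta(\Lambda^2\bar A)$. One can decide whether $z\in\theta(\Lambda^2V)$, and if not, then \eqref{eq:dioph} has no solution. So it suffices to consider $z\in[P,P]$.

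\begin{proof}[Proof of Theorem~\ref{thm:nil}]
The group $G_z$ splits as a graph of groups with two vertex groups, $P$ and the free group $B$ on $z$ and $t$, joined by two edges. The edge groups are infinite cyclic. One identifies the two copies of $z$, and the other identifies $a$ with $[z,t]$. So $G_z$ is torsion-free. Let $T$ be the Bass--Serre tree.

The subgroups $\langle z\rangle$ and $\langle[z,t]\rangle$ form a malnormal family in $B$. Hence $B$ is hyperbolic relative to them, and all its finitely generated subgroups are relatively quasiconvex. The edge groups are Noetherian, and at their ends in $B$ they are these maximal parabolic subgroups. In this situation the combination theorems of Dahmani \cite{Dahmani03} and of Bigdely and Wise \cite{BW} state that $G_z$ is hyperbolic relative to $\{P\}$ and that all its finitely generated subgroups are relatively quasiconvex.

Put $k=n+2$. The group $H_1(G_z)$ is free abelian of rank $k$, with basis $b_1,\dots,b_n,t,u$. Both edge groups have trivial image in it. We show that $G_z$ has rank at most $k$ exactly if \eqref{eq:dioph} is solvable.

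If \eqref{eq:dioph} is solvable, choose $\mathbf n$ by Lemma~\ref{lem:encode}. The subgroup generated by $t$, $u$ and the elements $b_ja^{n_j}$ contains $z$. So it contains $a=u[z,t]u^{-1}$ and equals $G_z$.

Conversely, let $G_z$ be generated by $k$ elements. Consider all choices of
\begin{itemize}
\item a $k$-generated group $\Lambda$ acting on a tree $T'$ with trivial edge stabilizers and finitely many orbits of edges,
\item an epimorphism $\phi\colon\Lambda\to G_z$ that is injective on vertex stabilizers, and
\item a $\phi$-equivariant map $f\colon T'\to T$ that sends edges to edges.
\end{itemize}
A free group acting on a subdivision of its Cayley tree provides one. Take one with the fewest orbits of edges.

The map $f$ is not injective. Otherwise a preimage of a non-trivial element fixing an edge of $f(T')$ would fix an edge of $T'$. So there are distinct edges $e,e'$ at a vertex $v$ with $f(e)=f(e')$. Suppose that they lie in different orbits. Folding them equivariantly gives a tree with trivial edge stabilizers and fewer orbits of edges \cite{BF}. Now $\Lambda$ is the free product of the new vertex groups and a free group. Replacing each vertex group by its image under $\phi$ gives a choice that contradicts minimality.

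Thus $e'=\lambda e$ for some $\lambda\neq1$, and $\lambda$ fixes $v$, because the action preserves the bipartition of $T'$ induced from $T$. After a conjugation, $A=\phi(\Lambda_v)$ lies in $P$ or in $B$. It contains $g=\phi(\lambda)\neq1$, which is conjugate within that vertex group into an incident edge group.

As $\Lambda$ is $k$-generated, $\phi$ induces an isomorphism $H_1(\Lambda)\to H_1(G_z)$. Since $\Lambda_v\cong A$ is a free factor of $\Lambda$, the group $H_1(A)$ embeds in $H_1(G_z)$ as a direct summand. The image of $g$ in $H_1(G_z)$ is trivial, so $g\in[A,A]$.

If $A\leq B$, then $A$ is free, and it is cyclic because $B$ has cyclic image in $H_1(G_z)$. This contradicts $1\neq g\in[A,A]$. So $A\leq P$. No non-trivial power of $a$ is conjugate into $[P,P]$, so $g$ is a non-trivial power of the central element $z$. The image $\bar A\leq V$ of $A$ maps isomorphically onto a direct summand of $V/\Z a$. The inverse of this map extends to a section of $V\to V/\Z a$. Hence $\bar A\leq W_{\mathbf n}$ for some $\mathbf n$, and $g\in\theta(\Lambda^2W_{\mathbf n})$. By Lemma~\ref{lem:encode}, the system \eqref{eq:dioph} is solvable.
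\end{proof}

\section{Discussion}\label{sec:discussion}

Some hypothesis on subgroups is needed in Theorem~\ref{thm:main}, by \cite{BMS}. Tameness enters only in Lemma~\ref{lem:saturate}, where it makes the searches stop. For an arbitrary toral relatively hyperbolic group the algorithm may run forever, but any answer it returns is correct.

Theorem~\ref{thm:nil} shows that the peripheral groups cannot be allowed to be nilpotent. The step that fails can be seen in Lemma~\ref{lem:special}. In an abelian group, a tuple whose span contains a given new element can be changed so that one entry comes from a finite list. In a nilpotent group the element may be a product of commutators, and then the parameters are subject to quadratic equations.

\smallskip
Two natural cases are not treated here. The first is torsion. A torsion element can almost fix a long segment, so inequality \eqref{eq:turn} fails, and carriers would need finite edge groups. The second is that of $3$-manifolds with a non-trivial JSJ decomposition. There a parameter in one torus can be passed on to other tori through Seifert fibres or virtual fibres, and clusters no longer behave independently. In view of Theorem~\ref{thm:nil}, it is not clear which answer to expect for the rank problem in that class.

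Finally, no bound on the running time is claimed. Termination rests on the semi-algorithms in Lemma~\ref{lem:saturate} and on ascending chain conditions.

\end{document}
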